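# Kolyvagin's conjecture and Howard's main conjecture over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kolyvagin's conjecture and the Heegner point main conjecture of Perrin-Riou and Howard for modular elliptic curves over an arbitrary totally real field, twisted by a ring class character, at ordinary primes satisfying mild conditions. The primes above $p$ may be split or inert in the CM extension. We deduce a converse to the theorem of Gross–Zagier and Kolyvagin in this generality, with an exact formula for the Heegner index. The main ingredient is an Eisenstein congruence on $U(2,2)$ whose nontriviality is proved by counting zeros.

## 1. Introduction

Let $F$ be a totally real field of degree $d$, let $K/F$ be a CM extension, and let $E/F$ be a modular elliptic curve of conductor $\mathfrak n$. Let $\chi$ be a ring class character of $K$ of conductor $\mathfrak c$, cutting out the field $K_\chi$. For a prime $p$ put $\mathcal O=\mathbb Z_p[\chi]$ and $M^\chi=(M\otimes\mathcal O(\chi))^{\mathrm{Gal}(K_\chi/K)}$.

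Let $\Gamma\simeq\mathbb Z_p^d$ be the Galois group of the anticyclotomic extension of $K$, and put $\Lambda=\mathcal O[[\Gamma]]$ and $\mathbb T=T_pE\otimes\chi\otimes\Lambda$. Let $H^1_{\mathcal F}(K,\mathbb T)$ be the ordinary Selmer group, and let $X$ be the Pontryagin dual of the Selmer group of $\mathrm{Hom}(\mathbb T,\mu_{p^\infty})$.

Under the Heegner hypothesis, CM points give a Kolyvagin system $\{\kappa_n\}$ with $\kappa_1\in H^1_{\mathcal F}(K,\mathbb T)$. Kolyvagin conjectured that the derived Heegner classes do not all vanish. Perrin-Riou, and Howard [Ho2] for general $F$, conjectured that
$$\mathrm{char}(X_{\rm tor})=\mathrm{char}\big(H^1_{\mathcal F}(K,\mathbb T)/\Lambda\kappa_1\big)^2 .$$

Much is known for $F=\mathbb Q$ and $\chi=1$. Howard [Ho1] proved one divisibility and W. Zhang [Zh] proved Kolyvagin's conjecture in many cases. Zanarella [Za] and Burungale–Castella–Kim [BCK] deduced the main conjecture from Zhang's work. The hypotheses were relaxed in [Sw], [BCGS], [CS1] and [LZ], and the preprint [OA] announces the $p$-converse and the BSD formula in corank at most one at every prime. Twisted main conjectures over $\mathbb Q$ are treated in [CS2].

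For general $F$, Euler systems give upper bounds on Selmer groups ([Ho2], [Ne2], [Fo], [Ta]). Wan [Wa] extended the lower bound of Skinner–Urban [SU] to Hilbert modular forms, for untwisted forms and $p$ split in $K$. We know of no proof of either conjecture over a general totally real field. The goal of this paper is to give one, which also covers twists and inert primes.

### 1.1. Main results

Write $\mathfrak n=\mathfrak n^+\mathfrak n^-$, with $\mathfrak n^+$ split and $\mathfrak n^-$ inert in $K$.

**Assumption 1.1.1.**

- (Heeg) The ideals $\mathfrak n,\mathfrak c,D_{K/F}$ are pairwise coprime, and $\mathfrak n^-$ is a square-free product of a number of primes congruent to $d-1$ modulo $2$.
- ($p$ big) The prime $p\ge5$ is unramified in $K/\mathbb Q$, and is prime to $\mathfrak{nc}$ and to the order of $\chi$.
- (ord) $E$ is ordinary at every prime above $p$.
- (res-surj) The map $G_F\to\mathrm{Aut}\,E[p]$ is surjective.
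- (not anom) $H^0(K_w,\tilde E[p]\otimes\chi)=0$ for $w\mid p$, where $\tilde E$ is the reduction.
- (min) $E[p]$ has Artin conductor $\mathfrak n$, we have $p\nmid Nv+1$ for $v\mid\mathfrak n$, and $H^0(K_w,E[p]\otimes\chi)=0$ for $w\mid \mathfrak n$.

If $E$ has no complex multiplication, ($p$ big), (res-surj) and (min) exclude only finitely many $p$.

Consider the Shimura curve of discriminant $\mathfrak n^-$ and Eichler level $\mathfrak n^+$, taken modulo the centre. Fix a map from its Jacobian to $E$ that is surjective on $p$-adic Tate modules. We send points to the Jacobian by $T_{\mathfrak r}-N\mathfrak r-1$, where $\mathfrak r$ is narrowly principal and $a_{\mathfrak r}\not\equiv N\mathfrak r+1 \pmod p$. This gives Heegner points $y_n\in E(K[\mathfrak cn])$.

A *Kolyvagin prime* is an inert prime $\ell\nmid p\mathfrak{nc}$ with $N\ell+1\equiv a_\ell\equiv0\pmod p$. Let $\sigma_\ell$ generate $(\mathcal O_K/\ell)^\times/(\mathcal O_F/\ell)^\times$. For a square-free product $n$ of such primes put
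$$D_n=\prod_{\ell\mid n}\sum_{i=0}^{N\ell}i\sigma_\ell^i,\qquad P_n=\sum_s\chi(s)\,sD_ny_n,$$
where $s$ runs over lifts of $\mathrm{Gal}(K[\mathfrak c]/K)$.

**Theorem A.** *Under Assumption 1.1.1 the Heegner point Kolyvagin system is primitive: $P_n\notin p\,(E(K[\mathfrak cn])\otimes\mathcal O)$ for some $n$.*

**Theorem B.** *Under Assumption 1.1.1, $H^1_{\mathcal F}(K,\mathbb T)$ is free of rank one over $\Lambda$, the module $X$ has rank one, and*
$$\mathrm{char}(X_{\rm tor})=\mathrm{char}\big(H^1_{\mathcal F}(K,\mathbb T)/\Lambda\kappa_1\big)^2 .$$

**Theorem C.** *Under Assumption 1.1.1 the following are equivalent:*

1. *$\mathrm{Sel}_{p^\infty}(E/K_\chi)^\chi$ has corank one;*
2. *$P_1$ has infinite order;*
3. *$\mathrm{ord}_{s=1}L(E/K,\chi,s)=1$.*

*When they hold,*
$$\mathrm{length}_{\mathcal O}\,\text{Ш}(E/K_\chi)[p^\infty]^\chi=2\,\mathrm{length}_{\mathcal O}\big(E(K_\chi)^\chi/\mathcal OP_1\big).$$

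**Corollary 1.1.2.** *Assume (Heeg) and that $E$ has no complex multiplication. Then $L(E/K,\chi,s)$ has a simple zero at $s=1$ if and only if $\chi$ occurs exactly once in $E(K_\chi)\otimes\mathbb C$ and $\text{Ш}(E/K_\chi)[p^\infty]^\chi$ is finite for every $p$.*

*Proof.* Among the primes that split completely in $K_\chi/\mathbb Q$, those with $a_{\mathfrak p}\notin\{0,1\}$ for all $\mathfrak p\mid p$ have density one. All but finitely many of them satisfy Assumption 1.1.1, so Theorem C gives one implication. The other is the Gross–Zagier formula [CST] together with [Ne2]. ∎

We obtain nothing at non-ordinary or anomalous primes.

### 1.2. Proof outline and organization of the paper

The central result is Theorem 3.1.2: if the anticyclotomic theta element $\theta$ of a form on a definite quaternion algebra has a zero, then some anticyclotomic twist has a nonzero Selmer group. As in [SU] and [Wa], we use Klingen Eisenstein series on $U(2,2)$ and Ribet's lattice construction, in a form close to [BC]. Our section at $p$ is of the kind used in [SU] and [Ei].

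The hard step in such arguments is to show that the Eisenstein series does not vanish where its constant terms do. We replace it by a count. If $\theta$ has $\lambda>0$ zeros, the constant terms have $2\lambda$ common zeros, while the Eisenstein series can vanish only to the order of $\theta$. Dividing out the vanishing leaves a nonzero cusp form at some point.

To reach Heegner points we raise the level as in [BD] and [Zh], but at one prime only. Following an idea of Mazur–Rubin [MR], we realize the transverse local conditions by twisting with a character of $p$-power order. The same twist produces the Kolyvagin derivative. When the resulting residual Selmer group vanishes, $\theta$ has no zeros. Its $\mu$-invariant is zero by Vatsal's method [Va], so it is a unit, and Theorem A follows. Theorems B and C are deduced from primitivity, which is the strategy of [Za].

Section 2 produces Selmer classes from cusp forms. Section 3 introduces theta elements, and Section 4 proves Theorem 3.1.2. Section 5 proves Theorems A, B and C. Three computations are deferred to the appendix.

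## 2. $p$-adic modular forms on unitary groups

### 2.1. Generalities

In Sections 2–4, $p\ge5$ is unramified in $K/\mathbb Q$, and we identify $\mathbb C$ with $\mathbb C_p$. Let $\eta$ be the character of $K/F$, and put $\mathcal O_p=\mathcal O_K\otimes\mathbb Z_p$. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\epsilon$ has Hodge–Tate weight $1$, so $\epsilon(z)=N(z)|z|$ on $K_p^\times$. The inert primes generate the narrow class group of $F$, so we may use an additive character that is unramified at $p$ and at all places split in $K$.

Let $G_n=U(n,n)$, with Siegel parabolic $\{m(a)n(b)\}$. All forms are holomorphic and invariant under the integral $n(b)$ at $p$. If $f$ has even weight $k$ and adelic Fourier coefficients $a_f(\beta,g)$, put
$$f[\beta,g,a]=N(\det a)^{k/2}a_f(\beta,g\,m(a)),\qquad g\in G_n(\mathbb A_f^p),\ a\in GL_n(K_p).$$
This vanishes unless $a^*\beta a$ is integral. It satisfies $f[\gamma^*\beta\gamma,g,a]=f[\beta,m(\gamma)g,\gamma a]$ for $\gamma\in GL_n(K)$, and it is $p$-adically bounded.

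A *$p$-adic form* is a uniform limit of such functions of fixed tame level. It is *cuspidal* if it vanishes for singular $\beta$. For $z\in K_p^\times\cap\mathcal O_p$ define
$$(U_zf)[\beta,g,a]=\mathbf 1(a^*\beta a\text{ integral})\,f[\beta,g,az].$$

Let $\mathcal R=\mathcal O_{\mathbb C_p}[[T]][1/p]$. A *family* of weight $k$ is a bounded $\mathcal R$-valued function of $(\beta,g,a)$ whose values at all points $T=\zeta-1$, $\zeta\in\mu_{p^\infty}$, are classical forms of weight $k$ and fixed tame level. We call these points *classical*.

**Lemma 2.1.1.** *Every Taylor coefficient of a family at a point $t$ of the open unit disc is a $p$-adic form.*

*Proof.* The remainder of the family modulo $\omega_m=(1+T)^{p^m}-1$ is a polynomial whose coefficients are classical forms, by Lagrange interpolation. Each Taylor coefficient of $\omega_m$ at $t$ tends to $0$ as $m\to\infty$. ∎

### 2.2. Density of classical cusp forms

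A vector-valued form of weight $\rho$ also gives functions $f[\beta,g,a]$: replace $N(\det a)^{k/2}$ by $\rho(a)$ and apply a linear form. Call $\rho$ *very regular* if it is a discrete series weight whose infinitesimal character has all gaps at least $2$. The next statement is Hida's density theorem [Hi2]. We recall the proof, since it is often stated only for split $p$.

**Proposition 2.2.1.** *A cuspidal $p$-adic form on $G_2$ of neat tame level is a uniform limit of finite sums of cusp forms that have the same tame level, are unramified at $p$, and have very regular weights.*

*Proof.* The signature is $(2,2)$ at every real place, so the ordinary locus of the associated PEL moduli space is dense and contains the cusps. The Igusa tower is a $GL_2(\mathcal O_p)$-torsor over the ordinary locus $Y$ of a toroidal compactification, with boundary $D$. The $f[\beta,g,a]$ are the $q$-expansions on this tower. By the $q$-expansion principle, a cuspidal $p$-adic form is a function on the tower vanishing along $D$. Equivalently, it is a section of $\mathcal M(-D)$, where $\mathcal M$ is the sheaf attached to the representation $M=C(GL_2(\mathcal O_p),\mathcal O_{\mathbb C_p})$.

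Irreducible mod $p$ representations of $GL_2(\mathcal O_p)$ are algebraic, so their sheaves are automorphic bundles. Twisted by $-D$, these have no higher direct images on the minimal compactification [La, Theorem 8.2.1.2], whose ordinary locus is affine. Hence $M\mapsto H^0(Y,\mathcal M(-D))$ is exact.

The polynomial functions on $GL_2(\mathcal O_p)$ whose constituents have highest weights far from the walls are dense in $M[1/p]$. Indeed, polynomials are dense, and one may multiply by
$$\prod_{\sigma:K\to\mathbb C_p}\big(1-(1-\sigma(a_{11})^e)(1-\sigma(a_{21})^e)\big),$$
which tends to $1$ as $e$ becomes divisible. So our form is a limit of sums of cuspidal sections over $Y$ of automorphic bundles of such weights. Multiplying by large powers of lifts of the Hasse invariant approximates these by classical cusp forms of very regular weight. ∎

### 2.3. Selmer classes from cusp forms

Let $\Pi$ be a cuspidal representation of $G_2$ of very regular weight, unramified at $p$. Its base change ([Lb], [Sn]) is an isobaric sum of cuspidal representations, since no gap equals $1$. By [CH] it has a semisimple four-dimensional representation $r_\Pi$ of $G_K$. We normalize it to have weight $-1$ and $r_\Pi^c\simeq r_\Pi^\vee(1)$. It is crystalline with distinct Hodge–Tate weights. Its Frobenius eigenvalues at the unramified places, including those above $p$, are given by the Satake parameters.

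Suppose the $U_z$ act on a vector of $\Pi$ by $p$-adic units $\epsilon(z)\delta(z)$. Then
$$\text{for each $w\mid p$, the restriction $r_\Pi|_{G_{K_w}}$ has a stable plane of determinant $\delta_w$.}\tag{2.3.a}$$
Indeed, the eigenvalue comes from a constituent of the Siegel Jacquet module, which selects two Frobenius eigenvalues. The character $\delta_w$ has their product as crystalline Frobenius, and the sums of the two largest Hodge–Tate weights as its weights. Since it is unit-valued, a Frobenius-stable plane with these eigenvalues is weakly admissible.

Fix an even $k\ge8$, and put $\epsilon_1=\epsilon^{k/2-1}$ and $\epsilon_2=\epsilon^{2-k/2}$.

**Proposition 2.3.1.** *Let $W$ be an absolutely irreducible two-dimensional $p$-adic representation of $G_K$, with a stable line $W^+$ and quotient $W^-$ at each $w\mid p$. Assume at each such $w$ that $W^+\neq\epsilon_1$, and that $W^+\epsilon_1$ is not the product of any other pair among $W^+,W^-,\epsilon_1,\epsilon_2$.*

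*Suppose a nonzero cuspidal $p$-adic form on $G_2$ has the Hecke eigenvalues of $W\oplus\epsilon_1\oplus\epsilon_2$ at almost all split places, and has $U_z$-eigenvalues $(\epsilon\epsilon_1W^+)(z)$. Then there is a nonzero class in $H^1(K,W\epsilon_1^{-1})$ that comes from $W^+\epsilon_1^{-1}$ at each $w\mid p$, and is unramified at the split places $w\nmid p$ of hyperspecial level.*

*Proof.* Let $\mathbf T$ be the completed algebra generated by these operators on the spaces of Proposition 2.2.1 and their $U_z$-translates. By that proposition the form defines a point $x$ of $\mathbf T$.

An element killed by all classical eigensystems is nilpotent, because parahoric invariants at $p$ have bounded dimension. So we may replace $\mathbf T$ by the reduced quotient of its local factor at $x$, in which classical points are dense. This ring carries a pseudocharacter interpolating the $r_\Pi$. It is noetherian, being generated over a pseudodeformation ring by finitely many $U_z$ [Ch].

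Take an irreducible component through $x$. After passing to a finite cover, the generic representation $r$ is a sum of absolutely irreducible representations. Property (2.3.a) is a closed condition, so it holds for $r$. Let $r_1$ be the constituent whose specialization at $x$ contains $\epsilon_1$.

We claim that $\dim r_1\ge2$. If a character $\psi$ is a constituent of some $r_\Pi$, then so is $\psi^{-c}\epsilon$. By purity the two have the same Hodge–Tate weights, so they are equal. If $r_1$ were a character, density would give $r_1r_1^c=\epsilon$, hence $\epsilon_1^2=\epsilon$, which is false.

Choose a curve through $x$ in the generic fibre on which $r_1$ stays irreducible, and let $A$ be the completed local ring of its normalization at a point above $x$. By Ribet's lemma, $r_1$ has an $A$-lattice whose reduction has $\epsilon_1$ as its only simple quotient. This reduction has a quotient $Q$ that is a nonsplit extension of $\epsilon_1$ by $W$ or by $\epsilon_2$.

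Complete this lattice to a lattice in $r$. At $w\mid p$ its reduction has a stable plane of determinant $W^+\epsilon_1$, whose constituents must be $W^+$ and $\epsilon_1$. The character $\epsilon_1$ occurs only once locally, so the plane maps onto the quotient $\epsilon_1$ of $Q$.

If the subobject of $Q$ is $\epsilon_2$, it follows that $Q$ splits above $p$. It also splits at every other place, because $H^1(K_w,\mathbb Q_p(3-k))=0$ there. But $\text{Ш}^1(K,\mathbb Q_p(3-k))$ is dual to $\text{Ш}^2(K,\mathbb Q_p(k-2))$, which vanishes by [So]. So the subobject is $W$, and $Q$ is the required class. ∎

## 3. Theta elements

### 3.1. The statement

Let $g$ be a Hilbert newform of parallel weight $2$, trivial character and level $\mathfrak n_g$. Let $\pi$ be its automorphic representation and $V$ its Galois representation, with $\det V=\epsilon$. Let $\xi$ be a ring class character of conductor $\mathfrak f$, of any order.

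**Assumption 3.1.1.**

1. The ideals $p,\mathfrak n_g,\mathfrak f,D_{K/F}$ are pairwise coprime, and $\mathfrak n_g^-$ is a square-free product of a number of primes congruent to $d$ modulo $2$.
2. The form $g$ is ordinary at each $\mathfrak p\mid p$, with unit root $\alpha_{\mathfrak p}$, stable line $V^+$ and unramified quotient $V^-$.
3. The reduction $\bar V|_{G_K}$ is absolutely irreducible.
4. $H^0(K_w,\bar V^-\otimes\bar\xi)=0$ for $w\mid p$, and $H^0(K_w,\bar V\otimes\bar\xi)=0$ for split $w\mid\mathfrak n_g\mathfrak f$.

Call a place *good* if it splits in $K$ and does not divide $p\mathfrak n_g\mathfrak f$.

Let $B\supset K$ be the definite quaternion algebra of discriminant $\mathfrak n_g^-$. Let $R\supset\mathcal O_K$ be an Eichler order of level $\mathfrak n_g^+$, and let $\phi$ be the eigenfunction on $B^\times\backslash\hat B^\times/\hat F^\times\hat R^\times$ attached to $g$. Choose $b_{\mathfrak f}\in\hat B^\times$, supported at $\mathfrak f$, with $K\cap b_{\mathfrak f}\hat Rb_{\mathfrak f}^{-1}=\mathcal O_{\mathfrak f}$. Let $\phi^\pm$ be any nonzero scalar multiple of
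$$b\mapsto\sum_{t\in\hat{\mathcal O}_K^\times/\hat{\mathcal O}_{\mathfrak f}^\times}\xi^{\pm1}(t)\,\phi(b\,t\,b_{\mathfrak f}).\tag{3.1.a}$$

Identify $R_p$ with $M_2(\mathcal O_{F,p})$ so that $\mathrm{diag}(p^M,1)$ is a CM point of conductor $p^M$. Put $\alpha=\prod\alpha_{\mathfrak p}$ and
$$\phi_M^\pm(b)=\alpha^{-M}\phi^{\pm,\rm ord}\big(b\,\mathrm{diag}(p^M,1)\big),$$
where "ord" denotes the ordinary stabilization. These functions are bounded and compatible under traces. They define a measure on the ends of the Bruhat–Tits trees above $p$, depending on a base vertex. Moving the base vertex at $\mathfrak p$ one step towards an end multiplies the measure near that end by $\alpha_{\mathfrak p}$.

Let $\Psi:\Gamma\to(1+T)^{\mathbb Z_p}$ be a surjection that is ramified at every prime above $p$, and put $\Xi=\xi\Psi$. Define the power series
$$\theta_\pm=\lim_M\sum_{t\in K^\times\hat F^\times\backslash\hat K^\times/\hat{\mathcal O}_{p^M}^\times}\Xi^{\pm1}(t)\,\phi_M^\pm(t).$$
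The same formula defines an element over the Iwasawa algebra of all of $\Gamma$.

By Waldspurger's formula [CST, Theorem 1.8] there are nonzero constants $C_0,C_1$ such that, for $\zeta$ of order $p^m$ with $m$ large,
$$L(\tfrac12,\pi_K\otimes\Xi_{\zeta-1})=C_0C_1^m\,\theta_+(\zeta-1)\theta_-(\zeta-1).\tag{3.1.b}$$
The two periods are complex conjugate up to nonzero factors, so $\theta_+\ne0$ implies $\theta_-\neq0$. We write $\lambda(\cdot)$ for the number of zeros in the open unit disc.

**Theorem 3.1.2.** *Under Assumption 3.1.1, suppose that $\theta_+\ne0$ and $\lambda(\theta_+)>0$. Then for some algebraic point $t$ of the open unit disc there is a nonzero class in $H^1(K,V\otimes\Xi_t)$ that is unramified outside $p\mathfrak n_g\mathfrak f$ and comes from $V^+\otimes\Xi_t$ at every $w\mid p$.*

### 3.2. A family of theta series

For an adelic point $h$ of a unitary group with $\det h=z/\bar z$, write $\Xi(h)=\Xi(z)$. Let $\Xi_0^{-1}$ be the function on $K_p$ equal to $\Xi^{-1}$ on $\mathcal O_p^\times$ and to $0$ elsewhere.

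Forms on $PGL_2$ pull back to $G_1$ through the adjoint group. Let $\mathcal W_2$ be the pullback of the space of holomorphic vectors of $\pi$ that are ordinary at $p$ and spherical at the good places.

View $B$ as a hermitian plane $H$ over $K$, with the reduced norm as its form. The group $U(H)$ consists of the maps $v\mapsto tvb^{-1}$ with $N(t)=N(b)$, and it maps to $PB^\times$. Isotropic lines of $H_p$ correspond to ends of the trees. Let $e\in R_p$ be a primitive isotropic vector belonging to the end $\lim\mathrm{diag}(p^M,1)$.

Let $h\in U(H)(\mathbb A_f)$, and let $\Phi$ be a Schwartz function on $H(\mathbb A_f^p)$ equal to $\mathbf 1_{R_v}$ at the good places. The Weil representation gives a family of weight $2$ on $G_1$:
$$\vartheta_{h,\Phi}[n,g,a]=\epsilon(a)\,\Xi(g\,m(a))\sum_{N(v)=n}(\omega(g)\Phi)(h^{-1}v)\,\mathbf 1_{hR_p}(av)\,\Xi_0^{-1}(\langle he,av\rangle).$$

**Lemma 3.2.1.** *There is a family $\Theta\in\mathcal R\otimes\mathcal W_2$ that is a $(p,T)$-adic limit of bounded $\mathcal R$-linear combinations of the $\vartheta_{h,\Phi}$, and has $\theta_-$ as one of its coefficients.*

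*Proof.* Let $U_M$ be the stabilizer of $R_p$ and of the line through $e$ modulo $p^M$. Let $U^p$ be small and hyperspecial at the good places. The sums
$$\sum_{h\in U(H)(F)\backslash U(H)(\mathbb A_f)/U^pU_M}\phi^-_M(h)\,\Xi^{-1}(h)\,\vartheta_{h,\Phi}$$
are well defined and compatible modulo the ideal generated by $\Xi(1+p^M\mathcal O_p)-1$. Let $\Theta$ be their limit. At a classical point it is the twist by $\Xi$ of a theta lift of $\pi^B\otimes\Xi^{-1}$. By Shimizu's theorem it lies in the pullback of $\pi$.

Unfold the coefficient at $n=N(v)$. At $p$ we sum over pairs $(hR_p,he)$ such that $av\in hR_p$ and $\langle he,av\rangle$ is a unit. These conditions force $hR_p$ to be spanned by $av$ and $he$. Replacing $a$ by $az$ replaces this basis by $(zav,\bar z^{-1}he)$. The factors involving $\Xi$ cancel, and the lattice moves $\mathrm{ord}_{\mathfrak p}(z\bar z)$ steps towards the end $he$. So $\Theta$ has $U_z$-eigenvalue $\epsilon(z)\prod\alpha_{\mathfrak p}^{\mathrm{ord}_{\mathfrak p}(z\bar z)}$. Its classical values therefore lie in a fixed finite-dimensional subspace of $\mathcal W_2$, and $\Theta\in\mathcal R\otimes\mathcal W_2$.

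Finally take $v=1$, whose stabilizer is $K^\times/F^\times$. At the finitely many ramified places, take $\Phi$ supported close to $1$. Then $\Theta[1,1,1]$ unfolds to a nonzero constant times the sum defining $\theta_-$, and we rescale. ∎

## 4. The Eisenstein congruence

We keep the hypotheses of Theorem 3.1.2. The weight $k\ge8$ satisfies $k\equiv2\pmod{2(p-1)}$, and "$k\to2$" is meant $p$-adically.

### 4.1. Siegel Eisenstein series

We use holomorphic Siegel Eisenstein series $E$ of weight $k$ on $G_3$, with sections satisfying $f(m(a)g)=|\det a|^{k/2}f(g)$. They converge absolutely. We take $f$ spherical at the good places and arbitrary at the other finite places not above $p$.

At $p$ the induced representation is irreducible and isomorphic to the one induced from $|\det|^{3-k/2}$ [KS]. Let $f_p$ correspond to the section $f'$ of the latter that is supported on the big cell, with $f'(wn(b))=\mathbf 1(b\text{ integral})$. For integral $a$, the operator $\sum_bn(b)m(a)$ multiplies $f'$ by $|\det a|^{k/2-3}$. On Fourier coefficients this says that, for all $S\ge0$,
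$$E[S,g,a]=\epsilon(\det a)^{k/2}\,\mathbf 1(a^*Sa\text{ integral})\,A(S,g),\tag{4.1.a}$$
with $A(S,g)$ independent of $a$. The Siegel operator sends $E$ to a Siegel Eisenstein series on $G_2$ with the same property.

For $j=1,2$, a positive definite $\beta$ of size $j$ has theta series $\vartheta_\beta(\Phi)$ of weight $j$ on $G_1$. For $j=1$ we use a splitting character that is unramified at $p$ and at the split places. Let $\mathcal I_j$ be the space of Eisenstein series of weight $k-j$ on $G_1$, with the complementary character, that are ordinary at $p$ and spherical at the good places.

Call $(\beta,g,a)$ *unimodular* if $\beta>0$, the matrix $a^*\beta a$ is unimodular, and at each good $v$ we have $g_v=m(c_v)$ with $c_v^*\beta c_v$ unimodular.

**Lemma 4.1.1.** *The Fourier–Jacobi coefficient of such a series on $G_{j+1}$ at a unimodular index is a finite sum of products*
$$\vartheta_\beta(\Phi\otimes\mathbf 1_{\mathcal O_p^j})\,E',\qquad E'\in\mathcal I_j,$$
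*with $\Phi$ unramified at the good places. For $j=2$, every such product occurs for some $f$.*

*Proof.* By [Ik, Theorem 3.2] the coefficient lies in the tensor product of the Weil representation and a principal series of $G_1$. At $p$ and at the good places it is invariant under the integral Heisenberg group, whose invariants in the Weil representation are spanned by the characteristic function of the lattice. The other factor is then spherical at the good places, and ordinary at $p$ by (4.1.a).

For $j=2$, the coefficients obtained as $f$ varies form a space that is stable under the Jacobi group at the remaining places. It is nonzero, because the local Whittaker functionals at $\mathrm{diag}(\beta,1)$ do not vanish on $f_p$ or on the spherical vectors. The principal series is irreducible, so by the Stone–von Neumann theorem this space is everything. ∎

### 4.2. The Klingen family

The ordinary stabilization of $g$ is a simple eigensystem at level $\mathfrak n_gp$. By Hida theory ([Hi1], [Wi]), for $k$ near $2$ there are ordinary newforms $g_k$ of weight $k$, trivial character and level $\mathfrak n_g$, defined over a fixed $p$-adic field, whose Hecke eigenvalues tend to those of $g$. Define $\pi_k$, $V_k$, $V_k^\pm$ and $\mathcal W_k$ as for $g$, again with $\det V_k=\epsilon$.

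Fix $\gamma\in PGL_2(\mathbb A_f^p)$, trivial at the good places. Let $h$ be a form of weight $k$ on $G_1$, of level $\Gamma_0(p^M)$ at $p$. Average $h$ over the centre and extend it by zero to a Hilbert modular form. Then translate by $\gamma$, average over $\Gamma_0(\mathfrak n_g)$ and apply the ordinary projector. Let $\ell_{k,\gamma}(h)$ be the coefficient of the stabilization of $g_k$ in the result.

At each level, $\ell_{k,\gamma}$ is the Petersson product with a vector of $\pi_k$, and $\ell_{k,\gamma}\circ U_z=V_k^+(z)\ell_{k,\gamma}$. The projector onto $g_k$ is a polynomial in one Hecke operator, with coefficients that converge as $k\to2$. So $\ell_{k,\gamma}$ is bounded and applies to families. Moreover $\ell_{k,\gamma}(h_k)\to\ell_{2,\gamma}(h_2)$ whenever $h_k\to h_2$ at fixed tame level.

Put $\mathbb F(y)=\Xi_0^{-1}(y_1)\mathbf 1_{\mathcal O_p}(y_2)$ for $y\in K_p^2$. Define a family $\mathcal K$ on $G_2\times G_1$ by the coefficients
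$$\Xi(g_1m(a_1))\,\epsilon(a_1\det a)^{k/2}\sum_{y\in K^2}\mathbb F(a^*ya_1)\,A\!\left(\begin{pmatrix}\beta&y\\y^*&n\end{pmatrix},(g,g_1)\right)\tag{4.2.a}$$
when $a^*\beta a$ and $a_1\bar a_1n$ are integral, and by $0$ otherwise. At a classical point $\mathbb F$ is locally constant. So there $\mathcal K$ is a twist of the restriction of a finite combination of unipotent translates of $E$.

Let $\mathcal E=\mathcal E_{f,\gamma}$ be the family on $G_2$ obtained by applying $\ell_{k,\gamma}$ in the second variable.

**Proposition 4.2.1.** *The family $\mathcal E$ has the Hecke eigenvalues of $V_k\Xi\oplus\epsilon_1\oplus\epsilon_2$ at the good places, and $U_z\mathcal E=(\epsilon\epsilon_1V_k^+\Xi)(z)\,\mathcal E$.*

*Proof.* By the pullback formula ([Sh, §22], [SU, §11]), each classical value is a Klingen Eisenstein series induced from $\pi_k\otimes\Xi$ and $|\cdot|^{(k-3)/2}$. This gives the first claim. Formula (4.2.a) shows that $U_z$ in the first variable acts on $\mathcal K$ as $\epsilon(z)^{k/2}\Xi(z)U_{\bar z}$ does in the second. This gives the second. ∎

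### 4.3. Singular coefficients

**Proposition 4.3.1.** *For $k$ near $2$ there is a nonzero Iwasawa function $L_k$, over a $p$-adic field independent of $k$, with $\lambda(L_k)=\lambda(\theta_+)+\lambda(\theta_-)$, that divides in $\mathcal R$ every singular coefficient of every $\mathcal E_{f,\gamma}$.*

*Proof.* We may assume $\beta=\mathrm{diag}(b,0)$ and, by the Iwasawa decomposition, that $g$ lies in the Klingen Levi subgroup at the good places. Only $y=(y_1,0)$ contributes to (4.2.a). Write the first row of $a$ as $cr$, with $c\in K_p^\times$ and $r$ primitive. Then
$$\mathbb F(a^*ya_1)=\mathbb F(r^*)\,\Xi_0^{-1}(\bar cy_1a_1).$$
So the coefficient is a multiple of a coefficient of a boundary family on $G_1$,
$$C[b,g',c]=\mathcal E[\mathrm{diag}(b,0),g'g_0,\mathrm{diag}(c,1)],$$
where $g_0$ is trivial at the good places.

The classical values of $C$ are constant terms of Klingen series, so they lie in $\pi_k\otimes\Xi$. The computation in Proposition 4.2.1 shows that they are ordinary. Hence $\Xi^{-1}C\in\mathcal R\otimes\mathcal W_k$.

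The coefficients at unimodular indices separate the elements of $\mathcal W_k$. Indeed, if they all vanish on a vector, its Whittaker function at the remaining tame places vanishes on the kernel of $\eta\circ\det$. By Assumption 3.1.1(3) there is an inert $v$ at which the vector is spherical and $a_v(g_k)\ne0$. Multiplying by $\mathrm{diag}(\varpi_v,1)$ shows that the Whittaker function vanishes on the other coset too.

It therefore suffices to treat unimodular indices. By Lemma 4.1.1 with $j=1$, these coefficients are, up to units, finite sums of terms
$$\ell_{k,\gamma}\big(\Xi\cdot\vartheta_b(\Phi\otimes\Xi_0^{-1})\cdot E'\big),\qquad E'\in\mathcal I_1.\tag{4.3.a}$$
Lemma A.1.1 constructs an $L_k$ dividing all of them. ∎

### 4.4. Nonsingular coefficients

**Proposition 4.4.1.** *For every $t$ in the open unit disc, some coefficient of some $\mathcal E_{f,\gamma}$ has order at most $\mathrm{ord}_t\,\theta_-$ at $t$.*

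*Proof.* Suppose that all coefficients of all the $\mathcal E_{f,\gamma}$ have order at least $i$ at $t$.

Given $h\in U(H)(\mathbb A_f)$, choose a $K$-basis $(x_1,x_2)$ of $H$ that spans $hR_p$, and let $\beta$ be its Gram matrix. Choose $a\in GL_2(\mathcal O_p)$ carrying it to a basis with first vector $he$. At each good $v$, choose $c_v$ carrying it to a basis of $hR_v$. This index is unimodular, and we identify $v\in H$ with $y=(\langle x_1,v\rangle,\langle x_2,v\rangle)$.

By Lemma 4.1.1 and (4.2.a), every $\ell_{k,\gamma}(\vartheta_{h,\Phi}E')$ with $E'\in\mathcal I_2$ is then a unit times a coefficient of some $\mathcal E_{f,\gamma}$. Passing to the limit in Lemma 3.2.1 gives
$$\mathrm{ord}_t\,\ell_{k,\gamma}(\Theta E')\ge i\quad\text{for all }\gamma\text{ and }E'.$$
The leading Taylor coefficient of $\Theta$ at $t$ is a nonzero $h_0\in\mathcal W_2$, and it occurs in degree at most $\mathrm{ord}_t\,\theta_-$. By Lemma A.2.1, $\ell_{k,\gamma}(h_0E')\neq0$ for some $\gamma$ and $E'$. Hence $i\le\mathrm{ord}_t\,\theta_-$. ∎

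### 4.5. Proof of Theorem 3.1.2

Take $k$ near $2$. Since $\lambda(L_k)>\lambda(\theta_-)$, there is a point $t_k$ with $\mathrm{ord}_{t_k}L_k>\mathrm{ord}_{t_k}\theta_-$. Choose $\mathcal E$ by Proposition 4.4.1, and take its leading Taylor coefficient at $t_k$. This is a nonzero $p$-adic form by Lemma 2.1.1. It is cuspidal by Proposition 4.3.1, and its eigenvalues are given by Proposition 4.2.1.

We check the hypotheses of Proposition 2.3.1 for $W=V_k\Xi_{t_k}$.

- The ratios of $W^+\epsilon_1$ to $W^+\epsilon_2$, $W^-\epsilon_1$ and $W^-\epsilon_2$ have the nonzero Hodge–Tate weights $k-3$, $k-1$ and $2k-4$.
- Equality with $W^+W^-$ or with $\epsilon_1\epsilon_2$ would give $\bar V^-\bar\xi^{\pm1}=1$, against Assumption 3.1.1(4).
- The reduction of $W^+$ is ramified and that of $\epsilon_1$ is trivial, so $W^+\ne\epsilon_1$.

We obtain a nonzero ordinary class $c_k\in H^1(K,V_k(1-k/2)\Xi_{t_k})$, unramified at the good places. It is also unramified at each nonsplit $w\nmid p\mathfrak n_g\mathfrak f$. There $\Xi$ has finite order and $V_k(-k/2)$ has nonzero weight, so the singular quotient of $H^1$ vanishes.

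The $t_k$ are roots of distinguished polynomials of fixed degree over a fixed field. Along some sequence $k\to2$ they therefore lie in one finite extension and converge to a point $t$. The residual representation is irreducible, so modulo each $p^j$ the lattices in $V_k(1-k/2)\Xi_{t_k}$ eventually agree with the lattice in $V\Xi_t$, together with their filtrations.

Scale $c_k$ to be integral with nonzero reduction. By Assumption 3.1.1(4), the local $H^1$ of the unramified quotient lattice, twisted as above, is torsion-free. So $c_k$ is ordinary integrally. Modulo $p^j$ the $c_k$ lie in a fixed finite group, and a diagonal argument gives the required class. ∎

## 5. The Kolyvagin system of Heegner points

From now on Assumption 1.1.1 holds.

### 5.1. Selmer groups and derived classes

Put $\bar T=E[p]\otimes\chi$. At $w\mid\mathfrak{nc}$ all local cohomology of $\bar T$ vanishes, by (min), the ramification of $\chi$, and local duality. The same then holds for $\mathbb T$. We impose the unramified condition away from $p\mathfrak{nc}$ and the ordinary condition at $p$.

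The resulting Selmer complex [Ne1] is perfect and commutes with specialization. By (res-surj) and (not anom) it is represented in degrees $1$ and $2$ by a matrix
$$\mathsf A:\Lambda^s\to\Lambda^s,\qquad\ker\mathsf A=H^1_{\mathcal F}(K,\mathbb T),\quad\mathrm{coker}\,\mathsf A=X,$$
where $s$ is the dimension of the Selmer group of $\bar T$. Since $\mathbb T^c\simeq\mathbb T^*(1)$, global duality makes $\mathsf A$ equivalent to its transpose.

Let $\mathcal L_j$ be the set of Kolyvagin primes whose Frobenius in $K_\chi(E[p^j])/F$ is conjugate to a fixed complex conjugation $\tau$. Let $\mathcal N_j$ be the set of their square-free products.

Let $\mathsf R$ be the residue field of $\mathcal O$, or $\mathcal O'/p^j$ for a specialization $\Lambda\to\mathcal O'$ to the integers of a $p$-adic field. For $\ell\in\mathcal L_j$ we have
$$H^1(K_\ell,\mathbb T\otimes\mathsf R)=H^1_f\oplus H^1_{\rm tr},$$
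with both summands free of rank two. The transverse classes are those that vanish on a Frobenius element corresponding to a uniformizer of $F_\ell$. Both summands are isotropic for the symmetric pairing $x\cup\tau y$. By global duality, the image of the Selmer group relaxed at $\ell$ is Lagrangian.

Let $\mathcal H(n)$ be the Selmer group over $\mathsf R$ with the transverse condition at $n$. Over the residue field we call it $S(n)$. The socle of $\mathcal H(n)$ is $S(n)$, with scalars extended. Flach's pairing gives
$$\mathcal H(n)\simeq\mathsf R^{e}\oplus M(n)\oplus M(n),\qquad e\in\{0,1\};\tag{5.1.a}$$
see [Ho1, Theorem 1.4.2], whose proof does not use $F=\mathbb Q$.

We will use the following remark on a hyperbolic plane over $\mathsf R$:
$$\text{every Lagrangian has the form }I\oplus\mathrm{Ann}(I)\text{ for an ideal }I.\tag{5.1.b}$$
To see this, take an element $(x,y)$ of the Lagrangian with $x$ of least valuation. Then $xy=0$. For any other element $(x',y')$ we get $x'y=0$, and so $xy'=0$. Now compare lengths.

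Applying $D_n$ to the $p$-stabilized Heegner points gives classes $\kappa_n\in H^1(K,\mathbb T/p^j)$ for $n\in\mathcal N_j$. They have three standard properties ([Ho2, §2.3 and §3], [Ne2, §5]).

1. Their specializations lie in $\mathcal H(n)$.
2. An isomorphism $H^1_f\simeq H^1_{\rm tr}$ carries $\mathrm{loc}_\ell\,\kappa_n$ to $\mathrm{loc}_\ell\,\kappa_{n\ell}$.
3. The residual class $\bar\kappa_n$ is the Kummer class of $P_n$ times the Euler factor at $p$, which is a unit by (not anom).

No denominator is needed in (1). At $\mathfrak{nc}$ the local cohomology vanishes. At $p$, the image of $\kappa_n$ in the cohomology of the étale quotient is unramified, and the unramified classes there vanish by (not anom).

### 5.2. Reduction at an admissible prime

Fix an inert prime $\mathfrak q\nmid p\mathfrak{ncr}$ with $N\mathfrak q^2\not\equiv1$ and $a_{\mathfrak q}\equiv\pm(N\mathfrak q+1)\pmod p$. Then $H^1(K_{\mathfrak q},\bar T)$ is a hyperbolic plane. Its isotropic lines are the unramified line and the ordinary line, which comes from $\mu_p\subset E[p]$. Let $S^{\mathfrak q}(n)$ be $S(n)$ with the ordinary condition at $\mathfrak q$. By (5.1.b),
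$$\dim S^{\mathfrak q}(n)=\dim S(n)\pm1.\tag{5.2.a}$$

The supersingular points modulo $\mathfrak q$ form the set $B^\times\backslash\hat B^\times/\hat F^\times\hat R^\times$, where $B$ has discriminant $\mathfrak n^-\mathfrak q$. CM points reduce to this set equivariantly [CV, §3]. The parametrization defines a Hecke eigenfunction $\bar\phi$ on it, with values in $E(\mathcal O_K/\mathfrak q)/p\simeq\mathbb F_p$. We need two known facts.

- The function $\bar\phi$ is nonzero. This is the surjectivity of the supersingular Abel–Jacobi map. It follows by Ribet's argument ([LT, §4], [Ta, §6]) from Ihara's lemma, which holds under (res-surj) by [MS, Theorem 1.1].
- The mod $p$ eigenspace containing $\bar\phi$ is a line. This is [Ma, Theorem 1.1]. It applies by (min), and the multiplicity is one because Frobenius at $\mathfrak q$ is not scalar.

So $\bar\phi$ is the reduction of an eigenfunction $\phi$ attached to a newform $g$, with $\bar V\simeq E[p]$. By (min), $g$ has level $\mathfrak{nq}$. Fix $m$ so large that a root of unity $\zeta$ of order $p^m$ satisfies $v(\zeta-1)<v(\varpi_g)$, where $\varpi_g$ is a uniformizer of the coefficient field of $g$.

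For $n\in\mathcal N_m$, choose a ring class character $\psi$ of conductor $n$ and $p$-power order with $\psi(\sigma_\ell)=\zeta$ for $\ell\mid n$. This is possible because $p\nmid[\mathcal O_K^\times:\mathcal O_F^\times]$. For $n=1$ take $\psi=1$. The pair $(g,\xi=\chi\psi)$ satisfies Assumption 3.1.1.

Normalize $\phi^+$ by dividing (3.1.a) by $\zeta-1$ once for each $\ell\mid n$. We have
$$\sum_i\zeta^i\sigma_\ell^i=\sum_i(\zeta^i-1)\sigma_\ell^i+\sum_i\sigma_\ell^i ,$$
and the last sum contributes $a_\ell(g)\in(\varpi_g)$. So $\phi^+$ is integral, and its reduction is obtained from $\bar\phi$ by applying $D_n$. Consequently
$$\theta_+(0)\text{ reduces to a unit times the image of }P_n\text{ in }E(\mathcal O_K/\mathfrak q)\otimes\mathcal O/p.\tag{5.2.b}$$
By Lemma A.3.1, the theta element over $\Gamma$ has nonzero reduction.

**Lemma 5.2.1.** *The matrix $\mathsf A$ has rank $s-1$, and $\dim S^{\mathfrak q}(1)$ is even.*

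*Proof.* For $n=1$, the reduced theta element is the image of $\kappa_1$ under reduction modulo $\mathfrak q$. Hence $\kappa_1\neq0$, and $\kappa_1(\nu)\ne0$ for some character $\nu$ of finite order. When a character component of a CM point has infinite order, the corresponding Selmer group has rank one [Ne2, Theorem 3.2]. So $\mathsf A(\nu)$ has rank $s-1$, and so does $\mathsf A$. Applying (5.1.a) at $\nu$ with $j$ large shows that $s$ is odd. Now use (5.2.a). ∎

### 5.3. Theorem A

**Proposition 5.3.1.** *If $n\in\mathcal N_m$ and $S^{\mathfrak q}(n)=0$, then $\bar\kappa_n\ne0$.*

*Proof.* A nonzero element of the residual Iwasawa algebra of $\Gamma$ stays nonzero on a dense open set of $\mathbb Z_p$-quotients. So we may choose $\Psi$, ramified at every prime above $p$, such that $\theta_+$ has nonzero reduction. By (5.2.b) it suffices to show that $\lambda(\theta_+)=0$, since $\theta_+$ is then a unit.

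Suppose not. Take the class $c$ of Theorem 3.1.2, scaled to be integral with reduction $\bar c\neq0$. We check that $\bar c$ lies in $S^{\mathfrak q}(n)$, which is a contradiction. At $p$ it is ordinary by (not anom). Only $\mathfrak q$ and the primes $\ell\mid n$ remain.

At $\mathfrak q$ the lattice is an extension of the trivial module by its Tate twist, with nonzero monodromy. So the local $H^1$ is torsion. It maps to zero in the $H^1$ of the trivial module, which is torsion-free. Hence $\bar c$ is ordinary at $\mathfrak q$.

At $\ell$, a generator of inertia acts by the scalar $\zeta$. So locally $c$ is the cocycle $\sigma\mapsto(\sigma-1)x/(\zeta-1)$, with $x$ in the lattice. The chosen Frobenius element is killed by $\Xi$, and it acts on the lattice of $V$ trivially modulo $\varpi_g$. By the choice of $m$, the class $\bar c$ vanishes on it. Hence $\bar c$ is transverse. ∎

If $\chi^2\ne1$, put $r(n)=\dim S^{\mathfrak q}(n)$. If $\chi^2=1$, then $\tau$ acts on $S^{\mathfrak q}(n)$, and we let $r(n)$ be the larger dimension of its two eigenspaces.

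**Lemma 5.3.2.** *Let $n\in\mathcal N_j$ with $\dim S^{\mathfrak q}(n)$ even and positive, and let $0\neq x\in H^1(K,\bar T\otimes\bar{\mathbb F}_p)$. There is an $\ell\in\mathcal L_j$ such that $\mathrm{loc}_\ell\, x\ne0$, the dimension of $S^{\mathfrak q}(n\ell)$ is even, and $r(n\ell)<r(n)$.*

*Proof.* Let $L=K_\chi(E[p^j])$. Restriction to $L$ is injective, because $\mathrm{Gal}(L/K)$ has a central element acting by $-1$. If $\ell$ has Frobenius $\tau\sigma$ with $\sigma\in G_L$, then $\mathrm{loc}_\ell\, c=c(\tau\sigma\tau)+c(\sigma)$.

Suppose $\chi^2\ne1$. The two terms are homomorphisms into non-isomorphic irreducible modules. So for independent classes $c_1,\dots,c_u$, the possible tuples of localizations form an $\mathbb F_p$-space that spans $(\bar T\otimes\bar{\mathbb F}_p)^u$. We ask that $\mathrm{loc}_\ell\, x\neq0$ and that two classes of $S^{\mathfrak q}(n)$ have independent localizations. This follows from the nonvanishing of one nonzero polynomial of degree $3<p$, so it can be arranged. The Lagrangian at $\ell$ is then $H^1_f$, and the dimension drops by two.

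Suppose $\chi^2=1$. We argue as in [Za, §2.2]. By (5.1.b), each eigenspace loses one dimension if its localization is nonzero, and gains one otherwise. Three subgroups of index at least $p$ cannot cover $G_L$. So we can make $\mathrm{loc}_\ell$ nonzero on $x$ and on each nonzero eigenspace. If one eigenspace is zero, the other has dimension at least two. In every case $r$ drops. ∎

*Proof of Theorem A.* By Lemmas 5.2.1 and 5.3.2 there is an $n\in\mathcal N_m$ with $S^{\mathfrak q}(n)=0$. Apply Proposition 5.3.1. ∎

### 5.4. Theorems B and C

**Proposition 5.4.1.** *Let $\nu:\Lambda\to\mathcal O'$ be a specialization at which $\mathsf A(\nu)$ has rank $s-1$. Then $\kappa_1(\nu)\neq0$ and*
$$\mathrm{length}\,(\mathrm{coker}\,\mathsf A(\nu))_{\rm tor}=2\,\mathrm{length}\big(\ker\mathsf A(\nu)/\mathcal O'\kappa_1(\nu)\big).$$

*Proof.* Let $2\rho$ be the left side. Take $j\ge m$ such that $\mathsf R=\mathcal O'/p^j$ has length $J>6\rho$, and let $\varpi$ be a uniformizer. By the *order* of an element we mean the length of the module it generates. In (5.1.a) put $\rho(n)=\mathrm{length}\,M(n)$. For $n=1$ we have $e=1$ and $\rho(1)=\rho$.

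Suppose that $e=1$ at $n$, that $\rho(n)\le\rho$, and that $S^{\mathfrak q}(n)\ne0$. Let $x\in\mathcal H(n)$ have order $J$. Choose $\ell$ by Lemma 5.3.2 applied to $\varpi^{J-1}x$, so that $\mathrm{loc}_\ell\, x$ is unimodular.

The Lagrangian at $\ell$ is the sum of $\mathsf R\,\mathrm{loc}_\ell\, x$ and a Lagrangian in a hyperbolic plane. By (5.1.b) there is an integer $a$ such that $\mathrm{loc}_\ell\mathcal H(n)$ has length $J+a$, and $\mathrm{loc}_\ell\mathcal H(n\ell)$ is cyclic of length $J-a$. Here $0\le a\le2\rho$. The two localization maps have the same kernel. So $\mathcal H(n\ell)$ has length $J+2\rho(n)-2a$ and contains an element of order at least $J-a$. Since $J>6\rho$, this forces $e=1$ at $n\ell$ and
$$\rho(n\ell)=\rho(n)-a .$$

Repeating this step, we reach an $n$ with $S^{\mathfrak q}(n)=0$. There $\rho(n)=0$ by (5.2.a), and $\kappa_n$ has order $J$ by Proposition 5.3.1.

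We now show, going backwards along the chain, that $\kappa_n$ has order $J-\rho(n)$. Assume this for $n\ell$. The summands $M(\cdot)$ are killed by $\varpi^\rho$, so they do not affect orders larger than $\rho$. A free generator of $\mathcal H(n\ell)$ therefore localizes to an element of order $J-a$. Hence $\mathrm{loc}_\ell\,\kappa_{n\ell}$ has order $J-a-\rho(n\ell)=J-\rho(n)$. By property (2), so does $\mathrm{loc}_\ell\,\kappa_n$. Since $\mathrm{loc}_\ell\, x$ is unimodular, so does $\kappa_n$.

For $n=1$ this is the assertion. ∎

*Proof of Theorem C.* Proposition 5.4.1 at the trivial character gives (1)$\Rightarrow$(2). The Gross–Zagier formula [CST, Theorem 1.5] gives (2)$\Leftrightarrow$(3). By [Ne2], statement (2) implies (1) and the finiteness of $\text{Ш}[p^\infty]^\chi$. The formula is then Proposition 5.4.1. ∎

*Proof of Theorem B.* The kernels of $\mathsf A$ and $\mathsf A^t$ are reflexive of rank one, hence free. Let $h$ and $h'$ generate them, and write $\kappa_1=fh$. The entries of each generator have no common factor. So $\mathrm{adj}\,\mathsf A=c\,h\,h'^{\,t}$, where $c$ generates $\mathrm{char}(X_{\rm tor})$. Since $\mathsf A$ is equivalent to $\mathsf A^t$, the entries of $h$ and of $h'$ generate the same ideal.

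For $\nu$ outside a hypersurface, Proposition 5.4.1 reads
$$v(c(\nu))+2v(h(\nu))=2v(f(\nu))+2v(h(\nu)).$$
By continuity, $|c(\nu)|=|f(\nu)|^2$ for all $\nu$. After removing their common factors, $c$ and $f^2$ become coprime elements with the same zeros in the open polydisc. So they have no zeros, and each is a power of $p$ times a unit. The powers agree because the absolute values do. Thus $(c)=(f)^2$. ∎

## Appendix A. Computations

### A.1. Computations for Proposition 4.3.1

**Lemma A.1.1.** *For $k$ near $2$ there is a nonzero $L_k$, over a $p$-adic field independent of $k$, with $\lambda(L_k)=\lambda(\theta_+)+\lambda(\theta_-)$, that divides every term (4.3.a).*

*Proof.* At a classical point, (4.3.a) is a Rankin–Selberg integral. For factorizable data it unfolds to the product of the local integrals
$$Z_v=\int_{N\backslash G_1(F_v)}f'_v(x)\,(\omega(x)\Phi_v)(1)\,\Xi(x)\,\overline{W_v(x)}\,dx,$$
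where $f'$ is the section defining $E'$ and $W$ is a Whittaker function of $\pi_k$. They depend on $T$ as follows.

- At the good places and at $p$, $Z_v$ is the same for all the terms, up to a unit of $\mathcal R$.
- At the infinite places and the nonsplit places away from $p$, $Z_v$ does not depend on $T$.
- At a split $v\mid\mathfrak n_g\mathfrak f$, $Z_v$ is a Laurent polynomial in $\Psi(\varpi_w)$ times Euler factors of $V_k(k/2-1)\Xi$. These Euler factors are units of $\mathcal R$, by Assumption 3.1.1(4).

Let $\Sigma$ be the set of places away from $p$ at which $g$, $\xi$, $K$ or our auxiliary characters ramify. We choose special data with $b=1$. Outside $\Sigma$ they are unramified. At $v\in\Sigma$, let $\Phi_v$ be the characteristic function of a small neighbourhood of $1$, and let $f'_v$ be supported on the Borel subgroup times a very small lower unipotent subgroup. Then $Z_v$ is a volume times $\overline{W_v(1)}$. Fix $\gamma$ so that these values are nonzero for $k=2$.

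Let $L_k$ be the resulting term. If it is nonzero, the list above shows that it divides all the others.

Up to a constant, the coefficient of $E'$ at a $p$-adic unit $n$ is $N(n)^{k-2}$ times a product of tame Whittaker functions. These are Laurent polynomials in the $Nv^{(k-2)/2}$ with bounded coefficients. As $k\to2$ they converge uniformly to the coefficients of the weight one Eisenstein series $E_1$ that has the same tame data and the big cell section at $p$.

The theta series is supported on unit indices. So after we apply $U_p$ to the product, only the unit indices of $E'$ contribute. Hence, after rescaling, $L_k\to L_2$, where $L_2$ is the term formed with $E_1$. It remains to compute $\lambda(L_2)$.

Let $\Xi$ have conductor $\mathfrak p^{u}$ at a classical point, with $u>0$. On level $\mathfrak p^{2u}$, the functional $\ell_{2,\gamma}$ is the Petersson product with the translate of the ordinary vector by the Atkin–Lehner element $w_{2u}$, multiplied by a factor of the form $CC'^u$. Change variables by $w_{2u}$ in $Z_{\mathfrak p}$. This has three effects.

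- The big cell section becomes the section supported on the Borel subgroup times $\Gamma_0(\mathfrak p^{2u})$.
- The Schwartz function $\Xi_0^{-1}$ is multiplied by a normalized Gauss sum. This is a root of unity, because $\Xi$ is trivial on $F_{\mathfrak p}^\times$.
- The Whittaker function becomes the ordinary one.

What remains is the integral of a constant over the units. So $Z_{\mathfrak p}$ is a root of unity times a nonzero factor of the form $CC'^u$.

Together with (3.1.b), this gives constants $a_0,a_1$ such that
$$v(L_2(\zeta-1))=v(\theta_+(\zeta-1))+v(\theta_-(\zeta-1))+a_1m+a_0$$
for $\zeta$ of large order $p^m$. In particular $L_2\neq0$. A nonzero Iwasawa function has valuation $\mu+\lambda/\varphi(p^m)$ at such points. Hence $a_1=0$ and $\lambda(L_2)=\lambda(\theta_+)+\lambda(\theta_-)$. Finally, $\lambda(L_k)=\lambda(L_2)$ for $k$ near $2$. ∎

### A.2. Computations for Proposition 4.4.1

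**Lemma A.2.1.** *If $0\ne h\in\mathcal W_2$, then $\ell_{k,\gamma}(hE')\neq0$ for some $\gamma$ and some $E'\in\mathcal I_2$.*

*Proof.* Both $h$ and $E'$ come from $PGL_2$, and extension by zero multiplies their product by $(1+\eta\circ\det)/2$. So $\ell_{k,\gamma}(hE')$ is a sum $Z+Z^\eta$ of two Rankin–Selberg integrals. The first represents $L((k-2)/2,\pi\times\pi_k)$, which is in the range of absolute convergence. It is therefore a product of nonzero local trilinear forms.

These forms are nonzero on the spherical vectors at the good places. At the other tame places the vectors of $\pi_k$ and $\mathcal I_2$ are arbitrary, so by irreducibility they can be chosen to pair nontrivially with $h$.

At $\mathfrak p\mid p$, the local functional on the product of the first two representations is an eigenfunctional for the Borel subgroup. It is unique up to a scalar, by Frobenius reciprocity and [Pr]. In Kirillov models it is the regularized integral of $W_1(a)W_2(-a)$ against the corresponding character.

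This integral is built from geometric series whose ratios have complex absolute value $N\mathfrak p^{(2-k)/2}$ or $N\mathfrak p^{(k-4)/2}$, so it has no pole. On the two ordinary vectors its value is
$$\big(1-\alpha_{\mathfrak p}(g)/\alpha_{\mathfrak p}(g_k)\big)^{-1}\neq0.$$
Thus $Z\neq0$ for suitable data.

To separate $Z$ from $Z^\eta$, take an inert $v$ at which these data are unramified and $a_v(g)\ne0$. Replace the section at $v$ by one of small support. Replace the vector of $\pi_{k,v}$ by the one with Kirillov function $\mathbf 1_{\mathcal O_v^\times}$, and then by the one with $\mathbf 1_{\varpi_v\mathcal O_v^\times}$. This gives nonzero multiples of the sum and of the difference of the two integrals away from $v$. They cannot both vanish. ∎

### A.3. Computations for Section 5.2

**Lemma A.3.1.** *With $\phi^+$ as in Section 5.2, the theta element over $\Gamma$ has nonzero reduction.*

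*Proof.* We use one observation repeatedly. A nonzero mod $p$ function with the Hecke eigenvalues of $E[p]$ is not invariant under $SL_2(F_v)$ at any place $v$ where $B$ splits. Otherwise it would factor through the reduced norm, by strong approximation.

*Step 1: $\bar\phi^+\ne0$.* We treat one prime $v\mid\mathfrak cn$ at a time. The translates at $v$ of a spherical eigenfunction form a quotient of
$$\mathcal U=C_c(\text{vertices of the tree},\bar{\mathbb F}_p)/(T_v-a_v).$$
This module has exactly one infinite-dimensional constituent, and the others are unramified characters ([Se], [Vi]). By the observation, the kernel of the quotient map is finite-dimensional. So $SL_2(F_v)$ acts trivially on it. We must show that the weight function $\mathsf w$ in (3.1.a) is not in this kernel.

Suppose $v\mid\mathfrak c$. Then $\mathsf w$ transforms under a nontrivial character of $\mathcal O_{K,v}^\times$, so it lies in the kernel only if it is zero in $\mathcal U$. Its support is at distance $u=\mathrm{ord}_v\mathfrak c$ from the vertices fixed by $\mathcal O_{K,v}^\times$. An element of the image of $T_v-a_v$ with such support takes equal values on vertices that have a common neighbour at distance $u-1$. The function $\mathsf w$ does not, because $\bar\chi$ has conductor exactly $v^u$.

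Suppose $v=\ell\mid n$. Then $\mathsf w$ takes the value $i$ on the $i$th neighbour of the base vertex. If it were in the kernel, $\mathsf w-u\mathsf w$ would be constant on the neighbours for every $u\in SL_2(\mathcal O_{F,\ell})$. Taking $u$ unipotent shows that $\mathsf w$ would be constant on $N\ell$ of the neighbours. But it takes every value in $\mathbb F_p$ equally often.

*Step 2: symmetrization.* Fix $\mathfrak p\mid p$. Let $G_0$ be the torsion subgroup of $\mathrm{Gal}(K[\mathfrak p^\infty]/K)$, and let $G'$ be the elementary $2$-subgroup generated by the primes ramified in $K/F$. Project $\bar\phi^+$ to its $\xi^{-1}$-component at these primes and stabilize it at $\mathfrak p$. Call the result $\phi'$. Each of these operations combines the values at two adjacent vertices, so $\phi'\neq0$ by the observation.

*Step 3: equidistribution.* Push the theta element forward to $\mathrm{Gal}(K[\mathfrak p^\infty]/K)/G_0$. The other primes above $p$ contribute Euler factors, which are units by (not anom). Up to units, the remaining coefficients at a large level $M$ are
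$$\sum_{\sigma\in G_0/G'}\bar\xi(\sigma)\,\phi'(\sigma t\,x_M),\qquad t\in\hat K^\times,\tag{A.3.a}$$
where $x_M$ is a CM point of conductor $\mathfrak p^M$.

If an element of $G_0$ is represented by an idele trivial at $\mathfrak p$, the ideal of that idele is conjugation-invariant, so the element lies in $G'$. The $\sigma$ in (A.3.a) are therefore pairwise inequivalent in the sense of Cornut–Vatsal. By [CV, Theorem 2.9 and Corollary 2.10], for large $M$ the tuples $(\sigma t\,x_M)_\sigma$ exhaust all tuples allowed by their reduced norms.

Suppose all the sums (A.3.a) vanish. Varying one entry of the tuple shows that $\phi'$ factors through the reduced norm on one coset of the kernel of $\eta\circ N$. If $\phi'$ is nonzero on that coset, its eigenvalues at split primes are Eisenstein. If it is zero there, its eigenvalues at inert primes vanish. Both conclusions contradict (res-surj). ∎
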